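# An inverse edge-isoperimetric theorem for rare events

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an increasing event in the $p$-biased cube whose members have on average $M$ pivotal elements. We prove that for every $L\ge1$, setting $e^{O(L)}M$ coordinates to $1$ raises the probability of $A$ to at least $e^{-M/L}$. This is sharp up to the implied constant, and it requires no assumption on $p$ or on the probability of $A$. It proves, in a strong form, the inverse isoperimetric conjecture of Kahn and Kalai that motivated global hypercontractivity. We deduce a sharp threshold theorem for rare events and the optimal Kahn–Kalai–Linial coalition theorem for sparse sets, answering a question of Bourgain, Kahn and Kalai. We also prove the Ellis–Narayanan conjecture on symmetric 3-wise intersecting families.

## 1. Introduction

Let $V$ be a finite set, and let $\mu_p$ be the law of the random set $x\subseteq V$ that contains each element independently with probability $p\in(0,1)$. An *up-set* is a nonempty family $A\subseteq 2^V$ closed under taking supersets. Its restriction by $S\subseteq V$ is $A_S=\{x\subseteq V\setminus S: x\cup S\in A\}$, so that $\mu_p(A_S)=\mu_p(A\mid x\supseteq S)$. Write $x-i=x\setminus\{i\}$, and call $i$ *pivotal* for $x\in A$ if $x-i\notin A$. Put
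$$K_p(A)=\log\frac1{\mu_p(A)},\qquad M_p(A)=p\,\frac{d}{dp}\log\mu_p(A).$$
Logarithms are natural. By the Margulis–Russo formula, $M_p(A)$ is the expected number of pivotal elements given $x\in A$. It is the edge boundary, or total influence, of $A$ relative to its measure.

### Previous work

The inverse isoperimetric problem asks what an upper bound on $M_p(A)$ says about $A$. For $\mu_p(A)$ bounded away from $0$ it is well understood, through the work of Kahn, Kalai and Linial [KKL], Friedgut and Bourgain [F], and Hatami [H], and the recent proofs of Friedgut's DNF conjecture by Liu and Meng [LM] and Filmus and Minzer [FM]. For rare events, Kahn and Kalai proposed the following in 2006.

**Conjecture** ([KK, Conjecture 6(a)]; 4.1(a) in the journal version). *For every $C$ there are $C',\delta>0$ such that if $A\ne2^V$ is an up-set with $M_p(A)\le CK_p(A)$, then some $S$ with $|S|\le C'K_p(A)$ satisfies $\mu_p(A_S)\ge(1+\delta)\mu_p(A)$.*

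This conjecture was a principal motivation for the global hypercontractive inequality of Keevash, Lifshitz, Long and Minzer [KLLM]. They proved that if $p\le 1/2$, $M\ge1$ and $M_p(A)\le M$, then some $S$ of size $O(M)$ has $\mu_p(A_S)\ge e^{-O(M)}$. This settles the conjecture when $C$ is a sufficiently small constant, and gives nothing for large $C$. The obstacle is that hypercontractivity loses a factor exponential in the degree, even in the sharp form of Keller, Lifshitz and Marcus [KLM]. For $p=1/2$, Keller and Lifshitz [KL] describe the sets for which $M_p(A)$ is within an *additive* constant of its minimum.

### Results

Throughout, $C_0=10^4$ and $C_1=3C_0$.

**Theorem 1.** *Let $0<p<1$ and let $A$ be an up-set with $M_p(A)\le M$. For every $L\ge1$ there is a set $S$ with*
$$|S|\le e^{C_0L}M\qquad\text{and}\qquad \mu_p(A_S)\ge e^{-M/L}.$$

Taking $M=CK_p(A)$ and $L=C/\varepsilon$ gives the following.

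**Corollary 2.** *If $M_p(A)\le CK_p(A)$ with $C\ge1$, and $0<\varepsilon<1$, then some $S$ with $|S|\le Ce^{C_0C/\varepsilon}K_p(A)$ satisfies $\mu_p(A_S)\ge\mu_p(A)^{\varepsilon}$.*

This implies the conjecture. Take $\varepsilon=1/2$ and $C'=Ce^{2C_0C}$. Then $S\neq\emptyset$, so $K_p(A)\ge1/C'$, and the measure grows by a factor of at least $e^{1/(2C')}$.

Theorem 1 is sharp up to the value of $C_0$ for every $p\le1/2$. Take $m$ disjoint blocks of size $w\ge1/p$, and let $A$ consist of the sets meeting every block. With $\ell=wp$ and $\theta=(1-p)^w\le e^{-\ell}$, we have $M:=M_p(A)\le4m\ell\theta$. If $|S|<m/2$, then $K_p(A_S)>m\theta/2\ge M/(8\ell)$. So for $L=8\ell$ one needs $|S|\ge m/2\ge Me^{L/8}/L$.

Integrating Theorem 1 gives a sharp threshold theorem with no hypothesis on the boundary.

**Theorem 3.** *Let $0<p\le q<1$ and $\kappa\ge1$. For every up-set $A$ there is a set $S$ with*
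$$|S|\le e^{C_1\kappa}K_p(A)\qquad\text{and}\qquad K_q(A_S)\le(p/q)^\kappa K_p(A).$$

For example, an increasing event of probability $e^{-K}$, with $K\ge2$, has probability at least $0.99$ once we plant $K^{O(1)}$ suitable elements and increase $p$ by one percent.

**Coalitions.** For an arbitrary $\mathcal F\subseteq2^{[n]}$, let
$$J_S(\mathcal F)=2^{|S|-n}\,|\{x\setminus S:x\in\mathcal F\}|.$$
This is the probability that a coalition $S$, seeing the other uniformly random bits, can force the outcome into $\mathcal F$.

If $\mathcal F$ has density $e^{-K}$ with $K\ge1$, then [KKL] gives a set $S$ of size $O(nK/\log n)$ with $J_S\ge0.9$. This is vacuous once the density is below a fixed negative power of $n$. Bourgain, Kahn and Kalai [BKK] showed that for density $n^{-C}$, some coalition of size $(1/2-\delta(C))n$ suffices. They asked whether there are families of polynomially small density on which no coalition of size $0.1n$ has influence $\Omega(1)$. There are none, because $K$ can be replaced by $\log K$.

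**Theorem 4.** *Let $n\ge2$, $K\ge1$ and $0<\varepsilon\le1/2$. If $|\mathcal F|\ge e^{-K}2^n$, then $J_S(\mathcal F)\ge1-\varepsilon$ for some $S$ with*
$$|S|=O\Big(\frac{n\log(K/\varepsilon)}{\log n}\Big).$$
*Conversely, there are $c,K_0>0$ such that for $K_0\le K\le n^{1/3}$, some $\mathcal F$ with $|\mathcal F|\ge e^{-K}2^n$ has $J_S(\mathcal F)\le16/\sqrt K$ whenever $|S|\le cn\log K/\log n$.*

Thus, for small fixed $\alpha$, the density needed to guarantee a successful coalition of size $\alpha n$ is $\exp(-n^{\Theta(\alpha)})$.

**Intersecting families.** A family is *symmetric* if its automorphism group is transitive on $[n]$. It is *regular* if all elements lie in equally many members, and *3-wise intersecting* if any three members, not necessarily distinct, share an element.

Ellis and Narayanan [EN] proved that symmetric 3-wise intersecting families have size at most $2^n/n^c$, and conjectured the bound $2^{n-cn^\delta}$. Frankston, Kahn and Narayanan [FKN] asked the same for regular increasing families. The best previous bound we know is $O(2^n\sqrt{\log n/n})$, due to Chang [C].

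**Theorem 5.** *There are $c,\delta>0$ such that every 3-wise intersecting $\mathcal F\subseteq 2^{[n]}$ that is symmetric, or regular and increasing, satisfies $|\mathcal F|\le2^{n-cn^\delta}$.*

Finally, Babai asked for the largest size $s(n,k)$ of a symmetric intersecting family of $k$-subsets of $[n]$. In the range below, the best previous upper bound we know is $\exp(-\Omega(n/k))\binom nk$ [KZ, KLM]. We match the construction of Ellis, Kalai and Narayanan [EKN].

**Theorem 6.** *Fix $\varepsilon>0$. For large $n$ and $n^{1/2+\varepsilon}\le k\le n/\log n$,*
$$s(n,k)=\exp\Big(-\Theta_\varepsilon\Big(\frac nk\log\frac nk\,\log n\Big)\Big)\binom nk.$$

### Method

We replace $1_A$ by a positive increasing function $F$ and study the ground state of $\mathcal L+\kappa\log(1/F)$, where $\mathcal L$ is the Laplacian of the cube. We minimize the lowest eigenvalue over three operations: smoothing $F$, fixing coordinates at a small cost, and slightly increasing $p$.

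Optimality under smoothing bounds the second derivatives of the ground state. This makes it cheap to reveal a sparse sample of the coordinates to which the ground state is sensitive. Given the sample, most other sensitive coordinates can be guessed with probability $e^{-O(\kappa)}$. Fixing the union of $e^{O(\kappa)}$ guesses then halves the Dirichlet energy, so the energy at the minimum must be small. A minimum-cut argument undoes the increase in $p$.

The proof of Theorem 1 is self-contained, but several ideas have precedents. The ground state transform, the IMS localization formula and Bochner-type identities are standard in spectral theory. Lemma 7 is an entropic relative of the inequalities in [KLLM, KLM]. Step 3 of Section 4 resembles correlation rounding [RT], and Step 4 uses posterior sampling as in [MNSZ]. Conditioning on small witnesses that impose only a decreasing condition on the other coordinates is an idea from [H].

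## 2. A logarithmic Sobolev inequality uniform in $p$

In Sections 2–4, $p$ is fixed and $z=p/(1-p)$. The expectation $\mathbb E$, norm and inner product refer to $\mu=\mu_p$. Write $f_S(x)=f(x\cup S)$ for $x\subseteq V\setminus S$, and $x_i=1_{i\in x}$. Let $E_i$ be the operator that averages over coordinate $i$, and put
$$\nabla_if(x)=f(x)-f(x-i),\qquad \mathcal L_i=(1+z)(I-E_i),\qquad\mathcal L=\sum_i\mathcal L_i.$$
For $i\in x$ we have $\mathcal L_if(x)=\nabla_if(x)$, while for $i\notin x$ we have $\nabla_if(x)=0$. The Dirichlet form is
$$\mathcal E(f,g)=\sum_i\mathbb E[\nabla_if\,\nabla_ig]=\langle f,\mathcal Lg\rangle .$$
In the orthonormal basis $\chi_T=\prod_{i\in T}(x_i-p)/\sqrt{p(1-p)}$,
$$\mathcal E(f):=\mathcal E(f,f)=(1+z)\sum_T|T|\hat f(T)^2.$$
For an up-set $A$ we have $\mathcal E(1_A)=M_p(A)\mu(A)$.

**Lemma 7.** *For $G:2^V\to(0,\infty)$, put $G[T]=\sum_{y\subseteq T}\mathbb E[G\mid x\cap T=y]$. For every real function $f$,*
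$$\mathbb E[f^2\log G]\le\sum_T\hat f(T)^2\big(2|T|+\log G[T]\big).$$

*Proof.* Write $v_\pm=\max(\pm v,0)$. For all real $v,\alpha,\phi$,
$$v(\alpha+\phi)^2\le(e^v-1)\alpha^2+(2+v_+)\phi^2. \tag{1}$$
Indeed, the right side minus the left is $(e^v-1-v)\alpha^2-2v\alpha\phi+(2+v_-)\phi^2$, so it suffices that $(e^v-1-v)(2+v_-)\ge v^2$. This is clear for $v\ge0$. For $v=-u<0$ it reads $(2+u)e^{-u}-2+u\ge0$, and this function vanishes at $0$ and has derivative $1-(1+u)e^{-u}\ge0$.

Suppose $|V|=1$. Apply (1) with $v=\log(G/\mathbb EG)$, $\alpha=\mathbb Ef$ and $\phi=f-\alpha$, and take expectations. Since $\mathbb Ee^v=1$ and $\max v\ge 0$,
$$\mathbb E[f^2\log G]\le(\mathbb Ef)^2\log\mathbb EG+\operatorname{Var}(f)\,(2+\log\max G).$$

In general, fix $i$ and write $f=f_0+\chi_if_1$, with $f_0,f_1$ functions on $2^{V-i}$. Put $G_0=E_iG$ and $G_1(y)=G(y)+G(y\cup\{i\})$. The one-coordinate case gives
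$$\mathbb E[f^2\log G]\le\mathbb E[f_0^2\log G_0]+\mathbb E[f_1^2(2+\log G_1)].$$
Since $G_0[T]=G[T]$ and $G_1[T]=G[T\cup\{i\}]$, induction on $|V|$ finishes the proof. ∎

**Corollary 8.**

(a) *If $F>0$ is increasing and $\|f\|=1$, then some $T$ satisfies*
$$|T|+\log(1/\mathbb EF_T)\le4\mathcal E(f)+\mathbb E[f^2\log(1/F)].$$

(b) *If $f\not\equiv0$, there are weights $w(U)\ge0$ for $U\subseteq V$, with $w(\emptyset)>0$, such that $Z(x)=\sum_{U\subseteq x}w(U)$ satisfies*
$$\sum_Uw(U)(ep)^{|U|}=\|f\|^2\qquad\text{and}\qquad\mathbb E[f^2\log(f^2/Z)]\le4\mathcal E(f).$$

*Proof.* (a) We have $F[T]\le2^{|T|}\mathbb EF_T$ and $3+\log2\le4$. By Lemma 7, the inequality holds on average when $T$ is drawn with probability $\hat f(T)^2$.

(b) By homogeneity, assume $\|f\|=1$. Let $\theta=1+z+e$, and let $w(U)$ be the coefficients of the multilinear polynomial
$$Z(x)=\sum_T\hat f(T)^2\,\theta^{-|T|}\prod_{i\in T}(1+z+x_i/p).$$
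Substituting $x_i=ep$ gives the first identity. For any $G>0$ we have $G[T]\le\mathbb E[G\prod_{i\in T}(1+z+x_i/p)]$. Hence Lemma 7 and Jensen's inequality give
$$\mathbb E[f^2\log G]\le(2+\log\theta)\sum_T|T|\hat f(T)^2+\log\mathbb E[GZ]\le4\mathcal E(f)+\log\mathbb E[GZ].$$
Take $G=f^2/Z+\epsilon$ and let $\epsilon\to0$. ∎

## 3. Ground states

For a decreasing function $W:2^V\to\mathbb R$, let
$$\Phi_p(W)=\min_{\|f\|=1}\big(\mathcal E(f)+\mathbb E[Wf^2]\big)$$
be the lowest eigenvalue of $\mathcal L+W$. For large $c$, the operator
$$P=cI-\mathcal L-W=\big(c-(1+z)|V|-W\big)+(1+z)\sum_iE_i$$
is positive definite, entrywise nonnegative and irreducible. It also preserves the cone of nonnegative increasing functions. By the Perron–Frobenius theorem, $\Phi_p(W)$ is a simple eigenvalue, and its unit eigenfunction $\psi=\lim_k P^k1/\|P^k1\|$ is **positive and increasing**. We call $\psi$ the ground state.

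Let $\nu=\psi^2\mu$, a probability measure, and define
$$b_i(x)=\frac{\psi(x-i)}{\psi(x)}\in(0,1],\qquad a_i=1-b_i,\qquad \mathcal E_\psi(g)=\sum_i\mathbb E\big[\psi(x)\psi(x-i)(\nabla_ig(x))^2\big].$$
Note that $a_i(x)=0$ for $i\notin x$. We use three quantities:
$$D=\mathcal E(\psi)=\mathbb E_\nu\sum_ia_i^2,\qquad N=\mathbb E_\nu\sum_ia_ib_i,\qquad Q=\sum_j\mathcal E_\psi(a_j).$$
Expanding both sides edge by edge shows that, for every $g$,
$$\mathcal E(\psi g)=\mathcal E(\psi,\psi g^2)+\mathcal E_\psi(g). \tag{2}$$

**Lemma 9.**

(a) *For every $f\ge0$, $\ \Phi_p(W)\|f\|^2\le\sum_i\mathbb E[(\nabla_if)_+^2]+\mathbb E[Wf^2]$.*

(b) $-p\,\partial_p\Phi_p(W)=(1+z)N$.

(c) $Q=-zD-\mathbb E_\nu\sum_ja_jb_j\nabla_jW$.

*Proof.* (a) Pairing the eigenvalue equation with $f^2/\psi$ gives
$$\Phi_p(W)\|f\|^2-\mathbb E[Wf^2]=\mathcal E(f^2/\psi,\psi).$$
With $u=f(x)$, $v=f(x-i)$ and $b=b_i(x)$, the corresponding term on the right is
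$$(1-b)(u^2-v^2/b)=(u-v)^2-(bu-v)^2/b.$$
The first expression is nonpositive if $u\le v$, and the second is at most $(u-v)^2$.

(b) In the variables $\varphi=\sqrt{\mu_p}\,f$, we are minimizing
$$\sum_x\sum_{i\in x}\big(\varphi(x)-\sqrt z\,\varphi(x-i)\big)^2+\sum_xW(x)\varphi(x)^2$$
over the Euclidean unit sphere. A simple eigenvalue is differentiable, and its derivative is computed by holding the eigenvector fixed. This gives $z\,\partial_z\Phi=-\sum_x\nu(x)\sum_ia_i(x)b_i(x)=-N$. Finally, $p\,\partial_p=(1+z)z\,\partial_z$.

(c) Let $H=\mathcal L+W-\Phi_p(W)$, so that $H\psi=0$. By (2), $\mathcal E_\psi(g)=\langle\psi g,H(\psi g)\rangle$. Since $\psi a_j=\nabla_j\psi$,
$$\mathcal E_\psi(a_j)=\langle\nabla_j\psi,(H\nabla_j-\nabla_jH)\psi\rangle .$$
Only points $x\ni j$ contribute, and $\nabla_j$ commutes with $\mathcal L_i$ for $i\ne j$. At $x\ni j$,
$$\mathcal L_j\nabla_j\psi=\nabla_j\psi,\qquad\nabla_j\mathcal L_j\psi=(1+z)\nabla_j\psi,\qquad W\nabla_j\psi-\nabla_j(W\psi)=-b_j\psi\,\nabla_jW.$$
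Substitute these and sum over $j$. ∎

## 4. Halving the energy by a restriction

The next proposition is the heart of the proof. We keep the notation of Section 3 and write $\mathbf P,\mathbf E$ for the random experiment constructed below.

**Proposition 10.** *Suppose that $D>0$ and that $s\in(0,1/8]$ satisfies $sQ\le D/8$ and $s\log(1+N/D)\le1/8$. Then there is a random set $J\subseteq V$ with*
$$\mathbf E|J|\le24e^{96/s}D\qquad\text{and}\qquad\mathbf E\,\Phi_p(W_J)\le\Phi_p(W)-D/2.$$

*Proof.* **Step 1: a sample of sensitive coordinates.** Draw $X\sim\nu$. Give each $i$ an independent exponential clock of rate $a_i(X)^2$, and let $R_t\subseteq X$ be the set of clocks that have rung by time $t$. For a given $t\le s$, put
$$k_R(x)=\mathbf P(R_t=R\mid X=x)^{1/2},\qquad\psi_R=\psi k_R.$$
Thus $\mathbf P(X=x,R_t=R)=\mu(x)\psi_R(x)^2$.

The Hellinger affinity of two Bernoulli laws with parameters $1-e^{-t\alpha^2}$ and $1-e^{-t\beta^2}$ is
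$$e^{-t(\alpha^2+\beta^2)/2}\Big(1+\sqrt{(e^{t\alpha^2}-1)(e^{t\beta^2}-1)}\Big)\ge e^{-t(\alpha-\beta)^2/2},$$
by Cauchy–Schwarz applied to the power series. Affinities multiply over independent coordinates, so
$$\sum_R(k_R(x)-k_R(y))^2=2-2\sum_Rk_R(x)k_R(y)\le t\sum_j(a_j(x)-a_j(y))^2.$$
Together with (2) and $\sum_Rk_R^2=1$, this gives
$$\sum_R\mathcal E_\psi(k_R)\le tQ\le\frac D8,\qquad\sum_R\mathcal E(\psi_R)\le\frac{9D}8. \tag{3}$$

**Step 2: weights that predict the sample.** In this step $t=s$. Apply Corollary 8(b) to each nonzero $\psi_R$, obtaining weights $w_R$. Define
$$w(U)=\sum_{R,U':\,R\cup U'=U}e^{-|R|}w_R(U'),$$
$$Z_R(x)=\sum_{R\subseteq U\subseteq x}w(U),\qquad\widetilde Z(x)=\sum_{U\subseteq x}e^{|U|}w(U).$$
These remain fixed for the rest of the proof. We have
$$\mathbb E\widetilde Z=\sum_Uw(U)(ep)^{|U|}\le\sum_R\|\psi_R\|^2=1.$$
Also $Z_R(x)\ge e^{-|R|}\sum_{U\subseteq x}w_R(U)>0$ whenever $R\subseteq\{i:a_i(x)>0\}$.

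We make three estimates, with $R=R_s$. First, Jensen's inequality gives
$$\mathbf E\log\frac{\widetilde Z(X)}{\psi(X)^2}\le\log\mathbb E\widetilde Z\le0.$$
Second, a Bernoulli variable with parameter at most $y\le1$ has entropy at most $y\log(e/y)$. Hence
$$\mathbf E\log\frac{\psi(X)^2}{\psi_R(X)^2}\le\mathbb E_\nu\sum_isa_i^2\log\frac e{sa_i^2}\le sD\log\frac es+2sD\log\Big(1+\frac ND\Big)\le\frac{5D}4.$$
The middle step is Jensen's inequality with weights $\nu(x)a_i(x)^2/D$, using $\mathbb E_\nu\sum_ia_i=D+N$. Third, Corollary 8(b) and (3) give
$$\mathbf E\log\frac{\psi_R(X)^2}{Z_R(X)}\le4\sum_R\mathcal E(\psi_R)+\mathbf E|R_s|\le\frac{9D}2+\frac D8.$$
Adding the three estimates, we find that
$$\Gamma(t):=\mathbf E\log\frac{\widetilde Z(X)}{Z_{R_t}(X)}\qquad\text{satisfies}\qquad\Gamma(s)\le6D.$$

**Step 3: choosing the time.** Put $\pi_i=Z_{R_t\cup\{i\}}(X)/Z_{R_t}(X)\le1$. Since $i$ joins $R_t$ at rate $a_i(X)^2$,
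$$\Gamma'(t)=\mathbf E\sum_ia_i(X)^2\log(1/\pi_i)\ge0,$$
where terms with $a_i(X)=0$ are omitted. Also $\Gamma(0)\ge0$. By the mean value theorem, there is $t\in(0,s)$ with
$$\Gamma(t)\le6D,\qquad\Gamma'(t)\le6D/s. \tag{4}$$
From now on $R=R_t$, and $k_R,\psi_R$ refer to this $t$.

**Step 4: guessing.** Let $\gamma=e^{-96/s}$ and $m=\lceil3/\gamma\rceil$. Given $(X,R)$, draw $U_1,\dots,U_m$ independently from the law
$$U\mapsto \frac{w(U)\,1[R\subseteq U\subseteq X]}{Z_R(X)}.$$
Put $J=\bigcup_lU_l\subseteq X$. By Jensen's inequality,
$$\mathbf E|U_1|\le\mathbf E\log\mathbf E[e^{|U_1|}\mid X,R]\le\Gamma(t).$$
Therefore $\mathbf E|J|\le6mD\le24e^{96/s}D$.

Given $(X,R)$, each $U_l$ contains $i$ with probability $\pi_i$. Considering separately the cases $\pi_i\ge\gamma$ and $\pi_i<\gamma$, we see that
$$(1-\pi_i)^m\le e^{-3}+\frac{\log(1/\pi_i)}{\log(1/\gamma)}.$$
So (4) gives
$$\mathbf E\sum_{i\notin J}a_i(X)^2\le e^{-3}D+\frac D{16}\le\frac D8. \tag{5}$$

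**Step 5: test functions for the restrictions.** Consider an outcome $\omega=(R,U_1,\dots,U_m)$ of positive probability, with its set $J$. For $x\supseteq J$, define
$$\ell_\omega(x)=\prod_{l=1}^m\frac{w(U_l)}{Z_R(x)},\qquad f_\omega(x)=\psi_R(x)\sqrt{\ell_\omega(x)}.$$
The denominators are positive, since $Z_R(x)\ge w(U_1)>0$. We have $\mathbf P(X=x,\omega)=\mu(x)f_\omega(x)^2$. Moreover, for fixed $x$ and $R$, the sum of $\ell_\omega(x)$ over all $(U_1,\dots,U_m)$ with $J\subseteq x$ is at most $1$.

The function $\ell_\omega$ is *decreasing* on the subcube $\{x\supseteq J\}$. Hence, for $i\in x\setminus J$,
$$\nabla_if_\omega(x)\le\sqrt{\ell_\omega(x)}\,\nabla_i\psi_R(x)=a_i(x)f_\omega(x)+\sqrt{\ell_\omega(x)}\,\psi(x-i)\nabla_ik_R(x).$$
Since $\psi(x-i)\le\psi(x)$, it follows that
$$(\nabla_if_\omega(x))_+^2\le2a_i(x)^2f_\omega(x)^2+2\ell_\omega(x)\psi(x)\psi(x-i)(\nabla_ik_R(x))^2. \tag{6}$$

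On this subcube $\mu$ is a constant multiple of the $p$-biased measure. So Lemma 9(a), applied to $W_J$, gives
$$\mathbf P(\omega)\,\Phi_p(W_J)\le\sum_{x\supseteq J}\mu(x)\Big(W(x)f_\omega(x)^2+\sum_{i\in x\setminus J}(\nabla_if_\omega(x))_+^2\Big).$$
Sum over $\omega$ and use (6), (5) and (3):
$$\mathbf E\,\Phi_p(W_J)\le\mathbb E_\nu W+2\,\mathbf E\sum_{i\notin J}a_i(X)^2+2\sum_R\mathcal E_\psi(k_R)\le\mathbb E_\nu W+\frac D2 .$$
Since $\Phi_p(W)=\mathbb E_\nu W+D$, this completes the proof. ∎

## 5. Proof of Theorem 1

We first prove the theorem while allowing a small increase in $p$.

**Proposition 11.** *Let $\kappa\ge1$ and $q=pe^{1/\kappa}<1$. Let $A$ be an up-set with $M_p(A)\le M$, where $M>0$. Then some $S$ with $|S|\le2e^{1540\kappa}M$ satisfies $\mu_q(A_S)\ge e^{-5M/\kappa}$.*

*Proof.* Fix $\epsilon\in(0,1)$ and put $\lambda=e^{-1540\kappa}$. Call a triple $(r,S,F)$ *admissible* if $r\in[p,q]$, $S\subseteq V$, the function $F:2^{V\setminus S}\to[\epsilon,1]$ is increasing, and
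$$\mathbb E_{\mu_q}F_T\le\mu_q(A_{S\cup T})+\epsilon\qquad\text{for all }T\subseteq V\setminus S. \tag{7}$$
By compactness, some admissible triple minimizes
$$\Psi(r,S,F)=\Phi_r\big(\kappa\log(1/F)\big)+\lambda|S|+2\kappa M\log(r/p).$$
Fix such a triple.

The triple $(p,\emptyset,\max(1_A,\epsilon))$ is admissible, and the test function $1_A/\|1_A\|$ shows that it has $\Psi\le M$. So at the minimizer, each of the three nonnegative terms of $\Psi$ is at most $M$. In particular, $|S|\le M/\lambda$ and $r<q$.

Use the notation of Sections 2 and 3 on $2^{V\setminus S}$, with bias $r$ and $W=\kappa\log(1/F)$. Then
$$\mathbb E_\nu\log(1/F)\le M/\kappa. \tag{8}$$
We compare the minimizer with three kinds of competitors.

*Increasing $r$.* Since $r<q$, minimality and Lemma 9(b) give $N\le2\kappa M$.

*Smoothing $F$.* Each $E_iF$ is increasing and takes values in $[\epsilon,1]$. It also satisfies (7): resampling a coordinate with bias $r$, when that coordinate has bias $q$ or is fixed to $1$, cannot increase the expectation of $F$. For small $t\ge0$, the function $F-t\mathcal LF$ is a convex combination of $F$ and the $E_iF$, so it gives an admissible triple. Differentiating $\Psi$ at $t=0$ and dividing by $\kappa$, we get
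$$0\le\mathbb E_\nu\frac{\mathcal LF}F=\mathcal E(\psi^2/F,F)=\mathbb E_\nu\sum_i(1-b_i^2e^{\xi_i})(1-e^{-\xi_i}),\qquad\xi_i:=\nabla_i\log F.$$
With $y_i=\xi_i+\log b_i$, the summand equals $a_i^2-b_i(e^{y_i}+e^{-y_i}-2)$, which is at most $a_i^2-b_iy_i^2$. Hence $\mathbb E_\nu\sum_ib_iy_i^2\le D$.

Since $b\log(1/b)\le1-b$, we also have
$$a_ib_i\xi_i=a_ib_iy_i+a_ib_i\log(1/b_i)\le\tfrac12(a_i^2+b_iy_i^2)+a_i^2.$$
As $-\nabla_iW=\kappa\xi_i$, Lemma 9(c) now gives $Q\le2\kappa D$.

*Restricting.* Suppose that $D>M/\kappa$. Then $\log(1+N/D)\le\log(1+2\kappa^2)\le2\kappa$, so Proposition 10 applies with $s=1/(16\kappa)$. Every triple $(r,S\cup J,F_J)$ is admissible, and
$$\mathbf E\,\Psi(r,S\cup J,F_J)-\Psi(r,S,F)\le-\frac D2+24\lambda e^{1536\kappa}D\le\Big(24e^{-4}-\frac12\Big)D<0.$$
This contradicts minimality. Hence $D\le M/\kappa$.

Now Corollary 8(a) with $f=\psi$, together with (8), gives a set $T$ with
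$$|T|+\log(1/\mathbb E_{\mu_r}F_T)\le5M/\kappa.$$
Both terms are nonnegative, so $|S\cup T|\le M/\lambda+5M\le 2M/\lambda$. By (7),
$$\mu_q(A_{S\cup T})+\epsilon\ge\mathbb E_{\mu_q}F_T\ge\mathbb E_{\mu_r}F_T\ge e^{-5M/\kappa}.$$
Since $V$ has finitely many subsets, we may let $\epsilon\to0$. ∎

To return from $q$ to $p$, we pass to a subfamily whose boundary stays small under every restriction and every increase of the bias.

**Lemma 12.** *For every $p$, every up-set $A$ contains an up-set $B$ such that $M_r(B_S)\le M_p(A)$ for all $S\subseteq V$ and all $r\in[p,1)$.*

*Proof.* For an arbitrary family $B$, put $\partial(B)=\sum_i\mu_p\{x\in B:x-i\notin B\}$. This is a directed cut function, so it is submodular. Let $M_0\le M_p(A)$ be the minimum of $\partial(B)/\mu_p(B)$ over all nonempty $B\subseteq A$. Then
$$\Delta(B):=\partial(B)-M_0\mu_p(B)\ge0\qquad\text{for all }B\subseteq A.$$
Choose $B\subseteq A$ of largest cardinality with $\Delta(B)=0$. It is nonempty.

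We claim that $B$ is an up-set. Fix $i$, and let $B_0,B_1\subseteq2^{V-i}$ be the sections of $B$ at $x_i=0$ and $x_i=1$. Writing $\Delta'$ for the same functional on $2^{V-i}$, with the same $M_0$,
$$\Delta(B)=(1-p)\Delta'(B_0)+p\Delta'(B_1)+p\,\mu_p(B_1\setminus B_0).$$
Let $B^-$ have sections $(B_0\cap B_1,B_1)$, and let $B^+$ have sections $(B_0,B_0\cup B_1)$. Both lie in $A$, and the last term above is the same for $B$, $B^-$ and $B^+$. Thus
$$\frac{\Delta(B^-)}{1-p}+\frac{\Delta(B^+)}p=\Delta'(B_0\cap B_1)+\Delta'(B_0\cup B_1)-\Delta'(B_0)-\Delta'(B_1)\le0.$$
So $\Delta(B^+)=0$, and maximality gives $B^+=B$. Hence $B_0\subseteq B_1$, proving the claim.

Let $\operatorname{piv}(x)$ be the number of elements pivotal for $x$ in $B$. For any up-set $U$ we have $\partial(B\setminus U)=\mathbb E_{\mu_p}[\operatorname{piv}\cdot1_{B\setminus U}]$, since $x\notin U$ implies $x-i\notin U$. Therefore
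$$\mathbb E_{\mu_p}[(\operatorname{piv}-M_0)1_B1_U]=\Delta(B)-\Delta(B\setminus U)\le0.$$
By linearity, $1_U$ may be replaced by any nonnegative increasing function. Taking the function $1_{x\supseteq S}\,\mu_r(x)/\mu_p(x)$ gives
$$M_r(B_S)\le\mathbb E_{\mu_r}[\operatorname{piv}\mid x\in B,\ x\supseteq S]\le M_0.\qquad∎$$

*Proof of Theorem 1.* If $M=0$, then $A=2^V$ and we take $S=\emptyset$. Otherwise let $\kappa=6L$ and $q=pe^{1/\kappa}$, and let $B$ be given by Lemma 12.

If $q\ge1$, then $K_p(A)\le K_p(B)=\int_p^1M_r(B)\,dr/r\le M/\kappa$, and again $S=\emptyset$ works.

If $q<1$, apply Proposition 11 to $B$. It gives $|S|\le2e^{9240L}M\le e^{C_0L}M$, and
$$K_p(A_S)\le K_p(B_S)=K_q(B_S)+\int_p^qM_r(B_S)\frac{dr}r\le\frac{5M}\kappa+\frac M\kappa=\frac ML.\qquad∎$$

## 6. Thresholds and coalitions

*Proof of Theorem 3.* We use induction on $|V|$, for all $p\le q$ simultaneously. Write $K_r=K_r(A)$, so that $r\,dK_r/dr=-M_r(A)$. If $A=2^V$, or if $M_r(A)>\kappa K_r$ throughout $[p,q]$, take $S=\emptyset$.

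Otherwise, let $r$ be the first point of $[p,q]$ with $M_r(A)\le\kappa K_r$. Then $0<K_r\le(p/r)^\kappa K_p$. Theorem 1, with $M=\kappa K_r$ and $L=2\kappa$, gives a set $J$ with
$$|J|\le\kappa e^{2C_0\kappa}K_r\le\tfrac12e^{C_1\kappa}K_r,\qquad K_r(A_J)\le K_r/2.$$
In particular $J\ne\emptyset$. By induction, there is $S'$ with $|S'|\le\frac12e^{C_1\kappa}K_r$ and $K_q(A_{J\cup S'})\le(r/q)^\kappa K_r$. Take $S=J\cup S'$. ∎

*Proof of Theorem 4.* Up-compressions preserve the size of a family and do not enlarge any of its traces [Fr]. So we may assume that $\mathcal F$ is an up-set $A$, in which case $J_S(A)=\mu_{1/2}(A_S)$. Put
$$\kappa=\frac{\log n}{2C_1},\qquad\eta=\frac{\log(2K/\varepsilon)}\kappa.$$
If $\eta>1/2$, take $S=[n]$. Otherwise $\kappa\ge1$ and $K\le n^{1/4}$. Theorem 3, with $p=1/2$ and $q=e^\eta/2$, gives $S_0$ with $|S_0|\le n^{3/4}$ and $\mu_q(A_{S_0})\ge1-\varepsilon/2$.

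Let $Y\sim\mu_{2q-1}$. Its union with an independent uniform set has law $\mu_q$. Hence
$$\mathbf E[1-\mu_{1/2}(A_{S_0\cup Y})]\le\varepsilon/2,\qquad\mathbf E|Y|\le2\eta n.$$
So some $Y$ has both $\mu_{1/2}(A_{S_0\cup Y})\ge1-\varepsilon$ and $|Y|\le4\eta n$. Take $S=S_0\cup Y$.

For the converse we use a random CNF, as in [BKK]. Since $n\ge K_0^3$, we may assume $n$ is large. Let $w=\lceil2\log_2n\rceil$ and $m=\lfloor K2^{w-1}\rfloor$. Choose independent uniform $w$-sets $T_1,\dots,T_m$, and let $A$ consist of the sets meeting all of them. Harris's inequality gives $\mu_{1/2}(A)\ge(1-2^{-w})^m\ge e^{-K}$.

If $c$ is small and $|S|\le cn\log K/\log n$, then $T_j$ misses $S$ with probability at least $(1-2|S|/n)^w\ge K^{-1/2}$. Since $2^w\ge n^2$, Chernoff's inequality and a union bound show that, with high probability, every such $S$ is missed by at least $\sqrt K\,2^w/8$ of the $T_j$.

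For uniform $x$, the events $x\cap T_j=\emptyset$ and $x\cap T_l=\emptyset$ have covariance $4^{-w}(2^{|T_j\cap T_l|}-1)\ge0$. The sum of these covariances over $j\ne l$ has expectation at most $K^2((1+w/n)^w-1)=o(1)$, so it is at most $1$ with high probability.

Fix $T_1,\dots,T_m$ with both properties. For each $S$ as above, the number of $T_j$ missing $S\cup x$ has mean $y\ge\sqrt K/8\ge1$ and variance at most $y+1$. By Chebyshev's inequality, $\mu_{1/2}(A_S)\le2/y\le16/\sqrt K$. ∎

## 7. Intersecting families

Let $A\subseteq 2^{[n]}$ be an up-set, let $p\le1/2$, and write $K=K_p(A)$. Put $\beta_i=\mu_p(i\text{ is pivotal}\mid A)$ and $\beta=\max_i\beta_i$. We need two simple estimates.

First, let $x\sim\mu_p$, and obtain $x^Y$ from $x$ by resampling the coordinates in $Y$. Resampling them one at a time and using a union bound gives
$$\Pr(x^Y\notin A\mid x\in A)\le|Y|\beta. \tag{9}$$

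Second, $\mu_p(i\in x\mid A)=p+(1-p)\beta_i$. Suppose all the $\beta_i$ are equal, and put $d=(1-p)\beta$. The relative entropy of $\mu_p(\cdot\mid A)$ with respect to $\mu_p$ is $K$, and it is at least the sum of the relative entropies of the marginals. Thus $K\ge nd^2/(2(p+d))$, which gives
$$\beta\le3\sqrt{pK/n}+4K/n. \tag{10}$$

Theorem 3 supplies a set whose planting makes $A$ likely. We need several such sets that are compatible with one another. To find them we use Nash's theorem that every finite symmetric game has a symmetric mixed equilibrium [N].

*Proof of Theorem 5.* Passing to the up-closure in the symmetric case, we may assume that the family is a regular 3-wise intersecting up-set $A$. Take $p=1/2$. Define $\kappa$ by $(4/3)^\kappa=10(K+1)$, and put
$$m=e^{C_1\kappa}(K+1)=(K+2)^{O(1)}.$$
We show that $\beta>1/(40m)$. Together with (10) and $K\ge\log2$, this gives $K\ge cn^\delta$, as required.

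Suppose instead that $\beta\le1/(40m)$. For sets $S,Y$, let $\mu_{S,Y}$ be the product measure with marginals $1/2$ on $Y$, $1$ on $S\setminus Y$, and $2/3$ elsewhere. Consider the game in which each of three players chooses a set of size at most $m$. A player who chooses $S$ receives $\mu_{S,Y}(A)$, where $Y$ is the union of the other two choices.

*The payoffs always sum to at most $2$.* At each coordinate, the three marginals are $(\frac23,\frac23,\frac23)$, or $(\frac12,\frac12,\frac12)$, or a permutation of $(1,\frac12,\frac12)$. Their sum is at most $2$ in every case. So the three measures can be coupled, coordinate by coordinate, so that the three random sets have no common element. At most two of these sets lie in $A$.

*Every mixed strategy has a good response.* Let two players independently use a mixed strategy $\sigma$, and let $Y$ be the union of their sets. The function $g(x)=\Pr(x^Y\in A)$, with the probability taken over $Y$ and the resampling, is increasing. By (9), $\mathbb E[1-g\mid A]\le1/20$. By Markov's inequality, the up-set $A'=\{g\ge0.9\}$ has $K_{1/2}(A')\le K+1$.

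Theorem 3 gives a set $S$ with $|S|\le m$ and $\mu_{2/3}(A'_S)\ge e^{-0.1}\ge0.9$. Playing $S$ earns $\mathbb E_{x\sim\mu_{2/3}}\,g(x\cup S)\ge0.81$.

In a symmetric equilibrium, each player therefore earns at least $0.81$. The total exceeds $2$, a contradiction. ∎

*Proof of Theorem 6.* The lower bound on $s(n,k)$ is [EKN, Lemma 3.1], which gives $s(n,k)\ge\exp(-O(\frac nk\log\frac nk\log n))\binom nk$ for $\sqrt n\log n\le k\le n/2$.

For the upper bound, let $p=k/n$ and let $A$ be the up-closure of an extremal family. It is symmetric and intersecting. By the local LYM inequality and $\Pr(\mathrm{Bin}(n,p)\ge k)\ge1/2$, we have $\mu_p(A)\ge\frac12s(n,k)/\binom nk$. So it suffices to obtain a contradiction from
$$K+1\le c\,p^{-1}\log(1/p)\log n,$$
where $c=c(\varepsilon)>0$ is small.

By (10), $\beta=O(\log n/\sqrt n)$. Put $m=\varepsilon\log n/(4p)$. Resampling $Y$ empties it with probability $(1-p)^{|Y|}$, independently of $x$. So for $|Y|\le m$, (9) gives
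$$\mu_p(x\setminus Y\notin A\mid A)\le(1-p)^{-m}m\beta=O(n^{-\varepsilon/2}\log^2n)\le1/20.$$

Let two players choose sets of size at most $m$. The payoff of $S$ against $Y$ is $\Pr_{x\sim\mu_{1/2}}((x\cup S)\setminus Y\in A)$. The two payoffs sum to at most $1$, since $(x\cup S)\setminus Y$ and $(x^c\cup Y)\setminus S$ are disjoint.

Given a mixed strategy $\sigma$, let $A'=\{x:\Pr_{Y\sim\sigma}(x\setminus Y\in A)\ge0.9\}$. As before, $A'$ is an up-set with $K_p(A')\le K+1$. Hence some $r\in[p,\sqrt p]$ has
$$M_r(A')\le\frac{2(K+1)}{\log(1/p)}\le M:=\frac{2c\log n}p\le p^{-2}.$$
Apply Theorem 1 at $r$ with $L=1$, and then Theorem 3 from $r$ to $1/2$ with $\kappa=5$. We obtain a set $S$ with
$$|S|=O(M),\qquad K_{1/2}(A'_S)\le(2\sqrt p)^5M\le32\sqrt p\le0.1.$$
If $c$ is small enough, then $|S|\le m$, and $S$ earns at least $0.81$ against $\sigma$. A symmetric equilibrium therefore has total payoff greater than $1$, a contradiction. ∎
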